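# All-Pairs Max-Flow in Truly Subquartic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

In undirected graphs with edge capacities, All-Pairs Max-Flow is now understood up to logarithmic factors. In the other standard settings, directed graphs and undirected graphs with node capacities, the fastest algorithm on dense inputs has been to solve every pair separately. This takes about $n^4$ time, even for unit capacities.

We give the first truly subquartic algorithm for all these settings. For polynomially bounded integer capacities, it finds a minimum cut for every pair, with high probability, in time $O(n^{2+\omega(1,1,2)/2+\varepsilon})$. With published bounds on matrix multiplication this is $O(n^{3.626})$. The result answers a question of Trabelsi (2026). The same algorithm solves the single-source problem in time $O(n^{(3+\omega)/2+\varepsilon})$.

## 1 Introduction

Given a graph with capacities and two nodes $s,t$, the Max-Flow problem asks how much flow can be sent from $s$ to $t$, or equivalently for the capacity of a minimum $st$-cut. Throughout, graphs have $n$ nodes, $m$ edges, and integer capacities bounded by a polynomial in $n$. One pair can be solved in time $m^{1+o(1)}$ [CKL+22], and a recent preprint reaches $\tilde O(m)$ [Wic26]. Repeating this for every pair solves All-Pairs Max-Flow in about $n^2m$ time.

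> *Must every pair of nodes pay for reading the whole graph?*

For undirected graphs with edge capacities the answer is no. Gomory and Hu [GH61] showed that $n-1$ flow computations suffice. Abboud, Krauthgamer and Trabelsi [AKT20] went below the resulting bound of $mn$, building a cut-equivalent tree of a unit-capacity graph in time $m^{3/2+o(1)}$ when Max-Flow takes almost-linear time. Later work achieved $m^{1+o(1)}$ for general capacities [ALPS23], and most recently a deterministic reduction to polylogarithmically many flow computations [DGH26]. Only logarithmic factors remain in this setting.

Directed graphs and node-capacitated graphs have no such trees, and progress there has been limited to special cases. For unit capacities there is an $O(m^\omega)$-time algorithm [CLL13], and an $m^{2+o(1)}$-time algorithm for undirected vertex connectivity [Tra25]. There are also faster algorithms when only small flow values are wanted [AGI+19, AJ23]. None of these solves a general dense instance in time $O(n^{4-\varepsilon})$.

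Conditional lower bounds explain part of this. Reductions from 3-Orthogonal-Vectors give $n^{3-o(1)}$ for sparse directed graphs [KT18] and for sparse undirected graphs with node capacities [AKT20], matching $n^2m$ when $m$ is near-linear. Reductions from 4-Clique suggest that a subquartic algorithm for dense graphs must use fast matrix multiplication [AGI+19, HLSW23].

The closest work to ours concerns verification. Trabelsi [Tra25, Tra26] showed that all the answers can be checked, given certificates, in time $O(n^{3.614})$, or $n^{3.5+o(1)}$ if $\omega=2$. He asked whether they can also be computed in time $O(n^{4-\varepsilon})$ [Tra26, Section 5].

### 1.1 The Challenge of Sharing Work Between Pairs

Let $\omega(1,1,\kappa)$ be the exponent of multiplying an $n\times n$ matrix by an $n\times n^\kappa$ matrix. Evaluating a cut takes one product of the capacity matrix with a vector. When all $n^2$ pairs do this together, each pays only $M=n^{\omega(1,1,2)-2}<n^{1.252}$ [Tra25]. So we may let every pair run its own algorithm, with matrix-vector products available at price $M$.

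The difficulty is that finding a cut is adaptive. A flow can be described by node potentials, but evaluating it requires, at every node, a sum over the neighbors of smaller potential. The order of the nodes depends on the pair, and the bucketing method of [Mat91, Tra26] then costs $n\sqrt M\ge n^{3/2}$. The interior point method of [LS14] makes about $\sqrt n$ iterations. One evaluation per iteration already costs $n^2$, even if $\omega=2$.

Our algorithm also makes about $\sqrt n$ steps, but all of them together cost about as much as one evaluation. It has three ingredients.

1. We cover the edges by clusters that the unknown minimum cut rarely splits. Measured from the cluster centers, the optimum is close to the current point in $\ell_1$-norm.
2. We give every edge a random threshold and ignore the edge until the potentials come near that threshold. Only about $n$ edges ever need attention.
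3. We move the potentials by proximal steps under a speed limit, so thresholds are approached in a controlled way. A node that pushes against the limit for too long is exempted from it. Only about $\sqrt n$ nodes are exempted, and we can afford to read all their edges.

### 1.2 Our Results

**Theorem 1.1.** *For every fixed $\varepsilon>0$ there is a randomized algorithm that, given a directed or undirected graph with polynomially bounded integer capacities on its edges or nodes, computes with high probability the maximum-flow value and a minimum cut for all pairs in time $O(n^{2+\omega(1,1,2)/2+\varepsilon})$.*

Since $\omega(1,1,2)<3.2517$ [LU18], the time is $O(n^{3.626})$, which beats $n^2m$ whenever $m\ge n^{1.626}$. Newer bounds on rectangular multiplication (see [Uzn26]) can be substituted directly. At $\omega=2$ the exponent equals $3.5$, as it does for Trabelsi's verifier. The theorem is unconditional. It does not reach $n^{\omega(1,1,2)}$, the time for evaluating $n^2$ given cuts, and it gives no improvement on sparse graphs.

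The algorithm uses no relation between the pairs, so it applies to any list of them.

**Theorem 1.2.** *Fix $\varepsilon>0$ and $0<\kappa\le2$. Given a directed graph with polynomially bounded integer edge capacities and $O(n^\kappa)$ pairs of nodes, one can compute with high probability a minimum cut and its capacity for each pair in time $O(n^{1+(\kappa+\omega(1,1,\kappa))/2+\varepsilon})$.*

Theorem 1.1 is the case $\kappa=2$, after the usual reductions that replace an undirected edge by two directed ones and split a capacitated node in two. The case $\kappa=1$ solves the single-source problem in time $O(n^{(3+\omega)/2+\varepsilon})\le O(n^{2.687})$.

**Sources of the techniques.** Batching the pairs by matrix multiplication is due to Trabelsi [Tra25, Tra26], and Lemma 2.2 extends his use of Matoušek's dominance technique [Mat91]. Sampling constraints and bounding the violated ones is in the spirit of [Cla95, Ass24]. The proximal analysis uses the three-point identity of [CT93], and the dyadic update schedule comes from robust interior point methods [LV21]. Wice's single-pair algorithm [Wic26] shares two features with ours: it works in coordinates where the target has small $\ell_1$-norm, and it controls a Bregman divergence in addition to the objective gap.

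**Roadmap.** Section 2 reduces Theorem 1.2 to an algorithm for one pair. Section 3 gives that algorithm, assuming a solver for certain smooth convex programs. Section 4 builds the solver, and Section 5 lists open problems.

## 2 Batching Many Cut Computations

**Conventions.** Let $\Lambda=\Theta(n^\varepsilon)$ be a power of two. Constants hidden in $O(\cdot)$, $\tilde O(\cdot)$ and the word "polynomial" may depend on $\varepsilon$ and on the capacity bound. In contrast, $O^*(X)$ means at most $\Lambda^cX$ for an absolute constant $c$. We take $n$ large, so every $\tilde O(1)$ quantity is below $\sqrt\Lambda$.

Let $C_{uv}$ be the capacity from $u$ to $v$. For $e=\{u,v\}$ put $c_e=c_{uv}=(C_{uv}+C_{vu})/2$. From now on, an *edge* is an unordered pair with $c_e>0$. We write $E$ for the set of edges, assumed nonempty, and $c(U)=\sum_{e\in U}c_e$.

**Runs.** A *random table* assigns an independent uniform number $\xi_{uv}\in(0,1]$ to every ordered pair. We draw $\tilde O(1)$ tables in advance. The *query matrices* are the following:

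- the matrix $(c_{uv})$;
- for every table and every power of two $q\in[n^{-O(1)},n^{O(1)}]$, the $0/1$ matrix of the pairs with $\xi_{uv}\le qc_{uv}$, and its transpose.

A *run* is an algorithm for one pair $s,t$. It may read entries of $C$ and of the tables, and the row and column sums of $C$. It may also multiply a query matrix by a vector of $O(\log n)$-bit numbers. Its *cost* is its running time, where each product is charged
$$M=n^{\omega(1,1,\kappa)-\kappa}\ge n .$$

**Theorem 2.1.** *There is a run of cost $O^*(n\sqrt M)$ that outputs an $st$-cut and its capacity. The cut is minimum with probability at least $1/2$.*

*Proof of Theorem 1.2.* Execute the runs of all pairs in rounds. In each round, every run advances to its next product. We answer all these products with one rectangular multiplication per query matrix, in time $O^*(n^\kappa M)$. There are $O^*(n/\sqrt M)$ rounds, so the total time is $O^*(n^{\kappa+1}\sqrt M)$. This also covers preparing the tables. Repeat $O(\log n)$ times independently, keep the smallest cut for each pair, and rescale $\varepsilon$. ∎

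### 2.1 Tools

A set of ordered pairs $(u,v)$ is *simple* if it is defined by a Boolean combination of $O(1)$ comparisons $\lambda(u)\le\lambda'(v)$, where $\lambda,\lambda'$ are arrays held by the run. Examples are "$|y_u-y_v|<\sigma$" and "$u,v$ lie in the same part of a given partition". A set of edges is simple if it consists of the edges in such a set.

**Lemma 2.2.** *Let $Q$ be simple, let $V_1,V_2\subseteq V$, and let $N$ be a query matrix.*

*(a) The sums $\sum_{v\in V_2:(u,v)\in Q}N_{uv}$, for all $u\in V_1$, can be computed at cost $\tilde O(n+\sqrt{|V_1||V_2|M})$. The same holds, to any inverse-polynomial precision, with $N_{uv}\exp(-|p_u-p_v|)$ in place of $N_{uv}$, for a given array $p$.*

*(b) Let $N$ be a $0/1$ matrix and $\mathcal K$ an explicit set of pairs. Suppose $o$ pairs of $(Q\cap(V_1\times V_2))\setminus\mathcal K$ have $N_{uv}=1$. Then they can be listed at cost $\tilde O\big(n+|\mathcal K|+(\sqrt{|V_1||V_2|}+o)\sqrt M\big)$.*

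*Proof.* We first split $Q\cap(V_1\times V_2)$ into disjoint rectangles $X_j\times Y_j$, with every node in $\tilde O(1)$ of them. Write $Q$ as a disjoint union of $O(1)$ conjunctions. For one comparison, sort the values of both sides together and cut at the median. The satisfying pairs separated by the median form a rectangle, and we recurse on both halves. Then apply the next comparison inside each rectangle.

(a) Treat each rectangle directly or by one product, whichever is cheaper. This costs $\min\{|X_j||Y_j|,M\}\le\sqrt{|X_j||Y_j|M}$, and Cauchy–Schwarz gives the bound. For the exponential weights, add the comparison $p_u\le p_v$. In each rectangle some number $\mu$ then separates the values on the two sides. Thus $\exp(-|p_u-p_v|)=\exp(-|p_u-\mu|)\exp(-|p_v-\mu|)$, with both factors at most $1$, and one product still suffices.

(b) Use (a), subtracting the pairs of $\mathcal K$, to find the nodes incident to a wanted pair. There are at most $o$ on each side. Decompose again on these nodes only. Rectangles with $|Y_j|\le\sqrt M$ are scanned directly, at total cost $\tilde O(o\sqrt M)$.

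Cut every other $Y_j$ into blocks of at most $\sqrt M$ nodes, making $\tilde O(o/\sqrt M)$ blocks in total. One product per block, again subtracting $\mathcal K$, tells which $u\in X_j$ have a wanted pair in that block. Scan the block for each such $u$. There are at most $o$ scans. ∎

We use that minimum-cost flow on $m$ arcs with polynomially bounded integer data can be solved, together with optimal integer potentials, in time $m^{1+o(1)}$ with high probability [CKL+22] (see also [Wic26, Theorem 2.1]). The next lemma is a standard consequence, in the spirit of [HS90].

**Lemma 2.3.** *Let $g_1,\dots,g_m$, where $n\le m\le n^{O(1)}$, be convex functions with polynomial Lipschitz constants. Suppose each is defined on an interval that contains $0$ and has $O(\log n)$-bit endpoints, and can be evaluated to any inverse-polynomial precision in time $\tilde O(1)$. Then $\sum_j g_j(y_{u_j}-y_{v_j})$ can be minimized up to any inverse-polynomial additive error in time $m^{1+o(1)}$, with high probability.*

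*Proof.* Translate so that the current point is $0$ and $g_j(0)=0$. Let $\eta_0$ be a sufficiently small inverse-polynomial power of two. Let $\hat g_j\ge g_j$ interpolate $g_j$ linearly between $0$, the points $\pm2^i\eta_0$, and the endpoints.

If $|\alpha|\ge\eta_0$, there is a breakpoint between $\alpha/2$ and $\alpha$, so convexity gives $\hat g_j(\alpha/2)\le g_j(\alpha)/2$. For smaller $\alpha$ this holds up to $n^{O(1)}\eta_0$. Hence minimizing $\sum_j\hat g_j$ halves the optimality gap, up to a negligible error. After rounding the slopes, this minimization is the dual of a minimum-cost flow problem with $O(m\log n)$ arcs. Repeat $O(\log n)$ times. ∎

We need two more known facts.

- **Expander decomposition** [SW19]. Given a graph with $m$ edges and $\zeta\in(0,1)$, one can find with high probability, in time $\tilde O(m/\zeta)$, a partition whose parts induce graphs of conductance at least $\zeta$, with $\tilde O(\zeta m)$ edges between parts. Parallel edges can be handled by subdividing them.
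- **Chernoff's bound.** Let $Y$ be a sum of independent variables in $[0,\varrho]$. For $\delta\in(0,1]$ and $\lambda\ge1$, with probability at least $1-\exp(-\lambda)$,
$$|Y-\mathbb EY|\le\delta\,\mathbb EY+O(\varrho\lambda/\delta).\tag{1}$$

**Precision.** We describe the algorithm as if real numbers, and the minimizers from Lemma 2.3, were exact. We apply that lemma only to functions that are strongly convex, with inverse-polynomial modulus, on the relevant region. So the computed point can be made inverse-polynomially close to the true minimizer. Each inequality derived from optimality is polynomially Lipschitz in that point and is summed over polynomially many steps. All our tolerances are inverse polynomial, so $O(\log n)$-bit arithmetic suffices.

## 3 Algorithm for a Single Pair

A *potential* is a vector $y\in\mathbb R^V$ with $y_s=1$ and $y_t=0$. For $e=\{u,v\}$ write $|y_e|=|y_u-y_v|$. Put
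$$b_v=\tfrac12\sum_u(C_{vu}-C_{uv}),\qquad \Gamma_0=2c(E),\qquad Z(y)=\Gamma_0\sum_v\operatorname{dist}(y_v,[0,1])^2,$$
and define
$$f(y)=\sum_{u,v}C_{uv}(y_u-y_v)^++Z(y)=b\cdot y+\sum_{e}c_e|y_e|+Z(y).$$

Let $\mathrm{OPT}$ be the minimum cut capacity, and fix the indicator vector $y^*$ of one minimum cut. For uniform $\theta\in(0,1)$, the cut $\{v:y_v>\theta\}$ has expected capacity at most $f(y)-Z(y)$. Hence $f(y)\ge\mathrm{OPT}+Z(y)$. In particular, $f(y)\le\mathrm{OPT}+\Gamma_0$ implies $y\in[-1,2]^V$.

For a vector $\tau\ge0$ of edge *widths*, let
$$f_\tau(y)=b\cdot y+\sum_ec_e\max\{|y_e|,\tau_e\}+Z(y).$$
This function is nondecreasing in $\tau$ and jointly convex in $(y,\tau)$.

A *layer* $(E_\ell,\mathcal P_\ell,\tau_\ell)$ consists of a simple edge set, a partition of $V$ such that each of these edges lies inside a part, and a width $\tau_\ell>0$. We smooth $f$ using
$$\phi(\alpha)=|\alpha|+\exp(-|\alpha|),\qquad \psi(\alpha)=(1+|\alpha|)\ln(1+|\alpha|)-|\alpha| .$$
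Note that $\phi''(\alpha)=\exp(-|\alpha|)$, $\psi''(\alpha)=1/(1+|\alpha|)$, and $\psi(\alpha)\ge\max\{0,|\alpha|-1\}$.

**Definition 3.1 (Smooth Program).** Take $O(1)$ layers, one of which is the *trivial layer* $(\emptyset,\{V\},1)$. Take coefficients $\pi_\ell$ with $\sum_{\ell:e\in E_\ell}\pi_\ell=1$ for every edge $e$, and a number $\rho$. All $\tau_\ell,\pi_\ell,\rho$ lie in $[n^{-O(1)},n^{O(1)}]$. The variables are a potential $y$ and a *center* for every part of every layer. Writing $z_{\ell,v}$ for the center of the part of $\mathcal P_\ell$ that contains $v$, the objective is
$$J(y,z)=b\cdot y+Z(y)+\sum_\ell\pi_\ell\sum_{e\in E_\ell}c_e\tau_\ell\,\phi\Big(\frac{|y_e|}{\tau_\ell}\Big)+\rho\sum_{\ell,v}\psi\Big(\frac{y_v-z_{\ell,v}}{\tau_\ell}\Big).$$

Observe that $J(y,z)\ge f(y)$. We prove the next theorem in Section 4.

**Theorem 3.2.** *Given a smooth program and a point with $J\le\mathrm{OPT}+\rho n\Lambda^{10}$, a run can compute the minimizer of $J$ up to any inverse-polynomial distance, with high probability, at cost $O^*(n\sqrt M)$.*

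### 3.1 Frames

The *dispersion* of $y$ in a partition $\mathcal P$ is
$$\operatorname{disp}_{\mathcal P}(y)=\sum_{K\in\mathcal P}\min_{z\in\mathbb R}\sum_{v\in K}|y_v-z|.$$
It is convex in $y$, and it does not increase when $\mathcal P$ is refined.

**Definition 3.3 (Frame).** A *frame of error* $\Gamma\le\Gamma_0$ consists of a potential $\bar y$ and $O(1)$ layers whose edge sets partition $E$, with widths in $[n^{-O(1)},3]$, such that:

- **(F1)** $f_\tau(\bar y)\le\mathrm{OPT}+\Gamma$, where $\tau_e$ is the width of the layer of $e$;
- **(F2)** in every layer, both $y^*$ and $\bar y$ have dispersion at most $\Lambda^5n\tau_\ell$.

**Lemma 3.4.** *From a frame of error $\Gamma\ge1/10$, a run can compute a frame of error $7\Gamma/\Lambda$, with probability $1-O(1/\Lambda)$, at cost $O^*(n\sqrt M)$.*

*Proof of Theorem 2.1.* The indicator vector of $\{s\}$ and the single layer $(E,\{V\},1)$ form a frame of error $\Gamma_0$. After $O(1)$ applications of Lemma 3.4 the error is below $1/10$. A random level cut of $\bar y$ then has expected capacity below $\mathrm{OPT}+1/10$. By integrality, it is minimum with probability at least $9/10$. One product gives its capacity. If the run exceeds its cost bound, we stop it and output the cut $\{s\}$. ∎

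It remains to prove Lemma 3.4. Fix the given frame and put $\gamma=\Gamma/\Lambda$. The first claim stretches some edges of a given set, and guarantees that $y^*$ cuts little of the rest.

**Claim 3.5.** *Let $n^{-O(1)}\le\sigma\le1/100$. Let $U$ be a simple edge set that is empty or has $c(U)>2\gamma/\sigma$. At cost $O^*(n\sqrt M)$ we can find, with high probability, a potential $y$ such that $f(y)\le\mathrm{OPT}+5\gamma$ and the edges of $U'=\{e\in U:|y_e|<\sigma\}$ cut by $y^*$ have total capacity at most $400\sigma c(U)$.*

*Proof.* Let $\pi=\gamma/(\sigma c(U))$, or $\pi=1/2$ if $U$ is empty. Let $\tau'_\ell=\tau_\ell/\Lambda^2$. Replace each layer of the frame by three layers with the same partition:

| edges | width | coefficient |
|---|---|---|
| $E_\ell\setminus U$ | $\tau'_\ell$ | $1$ |
| $E_\ell\cap U$ | $\tau'_\ell$ | $1-\pi$ |
| $E_\ell\cap U$ | $\max\{\sigma,\tau'_\ell\}$ | $\pi$ |

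Add the trivial layer and set $\rho=\gamma/(n\Lambda^8)$.

Let $\tilde y=(1-1/\Lambda)y^*+\bar y/\Lambda$. By joint convexity, $f_{\tau/\Lambda}(\tilde y)\le\mathrm{OPT}+\gamma$. For $y\in\{\bar y,\tilde y\}$, with medians as centers, we have $J\le f_{\tau/\Lambda}(y)+3\gamma$, because each of the following contributes at most $\gamma$.

- For terms of width $\tau'_\ell$ we have $\tau'_\ell\phi(\alpha/\tau'_\ell)\le\max\{|\alpha|,\tau_\ell/\Lambda\}+\exp(-\Lambda)$, and $c(E)\exp(-\Lambda)\le\gamma$.
- For terms of width $\sigma$ we have $\sigma\phi(\alpha/\sigma)\le|\alpha|+\sigma$, and $\pi\sigma c(U)\le\gamma$.
- By (F2), the $\psi$-terms sum to $O(n\Lambda^7\log n)\le\gamma/\rho$.

So $J\le\mathrm{OPT}+\Gamma+3\gamma\le\mathrm{OPT}+\rho n\Lambda^{10}$ at $\bar y$, and Theorem 3.2 applies. Also $J\le\mathrm{OPT}+4\gamma$ at $\tilde y$. Let $\hat y$ be the potential of the minimizer, and output a sufficiently accurate approximation $y$. Then $f(y)\le\mathrm{OPT}+5\gamma$, and $|\hat y_e|\le2\sigma$ for all $e\in U'$.

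The gradient of $J$ vanishes at the minimizer. Hence the amounts by which the convex terms of $J$ at $\tilde y$ exceed their tangents at the minimizer sum to at most $4\gamma$.

Let $e\in U'$ be cut by $y^*$, so $|\tilde y_e|\ge1/2$. Consider its term of coefficient $\pi$, whose width $\sigma'$ lies in $[\sigma,1/100]$. At $\hat y$, the function $\sigma'\phi(\cdot/\sigma')$ has value at most $3\sigma'$ and slope at most $1-\exp(-2)$ in absolute value. So the excess of this term is at least
$$\pi c_e\big(\exp(-2)|\tilde y_e|-5\sigma'\big)\ge\pi c_e/100 .$$
These edges therefore have total capacity at most $400\gamma/\pi=400\sigma c(U)$. ∎

**Claim 3.6.** *For nonempty $U$ and for $U'$ as in Claim 3.5, we can find at cost $O^*(n\sqrt M)$, with probability $1-O(1/\Lambda)$, a partition $\mathcal P$ such that $\operatorname{disp}_{\mathcal P}(y^*)\le\Lambda^3n\sigma$ and the edges of $U'$ between different parts have total capacity at most $c(U)/\sqrt\Lambda$.*

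*Proof.* Let $q=\Theta(n\Lambda/c(U))$ be a power of two. Using a fresh table, form a multigraph with $\lceil qc_e\rceil$ copies of every $e=\{u,v\}\in U'$, $u<v$, that has $\xi_{uv}\le qc_e$. The expected number of copies of $e$ is between $qc_e$ and $2qc_e$. With high probability there are $O(n\Lambda)$ copies in all, and Lemma 2.2(b) lists them. Let $\mathcal P$ be an expander decomposition with $\zeta=1/\Lambda$.

In expectation $y^*$ cuts $O(\sigma n\Lambda)$ copies. By Markov's inequality it cuts at most $\sigma n\Lambda^2$ copies, with probability $1-O(1/\Lambda)$. In each part, the smaller side of the cut has at most $\Lambda$ times as many nodes as there are cut copies inside the part. This gives the dispersion bound.

Apply (1) with a union bound over all $n^n$ partitions. With high probability, for every partition, if the edges of $U'$ between parts have capacity $c'$, then at least $qc'/2-O(n\log n)$ copies lie between parts. For $\mathcal P$ only $\tilde O(n)$ copies do, so $c'=\tilde O(c(U)/\Lambda)$. ∎

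*Proof of Lemma 3.4.* We collect *witnesses*, which are pairs $(y,\tau')$ with $f_{\tau'}(y)\le\mathrm{OPT}+7\gamma$. An edge is *$\sigma$-wide* if some collected witness gives it width at least $\sigma$. We obtain witnesses in two ways.

1. Every output $y$ of Claim 3.5 is a witness with $\tau'_e=|y_e|$.
2. Let $y^0$ be the output for $U=\emptyset$. If $\sigma c(U)\le2\gamma$, then $y^0$ with width $\sigma$ on $U$ and $0$ elsewhere is a witness.

Let $\sigma_i=\Lambda^i\gamma/c(E)$. A witness of the second kind makes all edges $\sigma_0$-wide. We now assign the edges to *groups*, each with a partition and a scale. For $i=1,2,\dots$, as long as $\sigma_i\le1/100$, let $U$ be the set of unassigned edges and repeat the following while $c(U)>2\gamma/\sigma_i$.

- Apply Claim 3.5 with $\sigma=\sigma_i$. Its output makes $U\setminus U'$ $\sigma_i$-wide.
- Apply Claim 3.6. The edges of $U'$ inside parts become a group with partition $\mathcal P$ and scale $\sigma_{i-1}$.
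- Replace $U$ by the remaining edges of $U'$.

When this loop ends, a witness of the second kind makes $U$ $\sigma_i$-wide. So all unassigned edges are now $\sigma_i$-wide. After the last $i$, the unassigned edges form a group with partition $\{V\}$ and scale $\sigma_i>1/(100\Lambda)$.

There are $O(1)$ scales. Each needs $O(1)$ repetitions, because $c(U)$ drops by a factor $\sqrt\Lambda$ every time. So there are $O(1)$ groups and witnesses, all sets involved are simple, and their capacities are available from Lemma 2.2(a). In a group of scale $\sigma$, every edge is $\sigma$-wide and $y^*$ has dispersion at most $\Lambda^4n\sigma$.

Let $(\bar y',\tau')$ be the average of all witnesses. By convexity it is a witness, and $\tau'_e\ge\sigma/\Lambda$ in a group of scale $\sigma$. Give each edge $e$ of this group the largest width $\tau''\in\{\sigma/\Lambda,\sigma,\Lambda\sigma,\dots\}$ that is at most $\max\{\sigma/\Lambda,|\bar y'_e|\}$. Then $\tau''\le\max\{\tau'_e,|\bar y'_e|\}$, so (F1) holds with error $7\gamma$. Also $\tau''\le3$ and $|\bar y'_e|<\Lambda\tau''$.

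For each group and each width $\tau''$, cut the real line into intervals of length $2\Lambda\tau''$ in two ways, offset by $\Lambda\tau''$. Refine the group's partition according to the interval containing $\bar y'_v$. Every edge of width $\tau''$ lies inside a part of at least one of the two refinements, and we assign it to the first such refinement. This gives $O(1)$ layers. In each, $\bar y'$ has dispersion at most $\Lambda n\tau''$ and $y^*$ has dispersion at most $\Lambda^4n\sigma\le\Lambda^5n\tau''$. This is (F2). ∎

## 4 Solving a Smooth Program

We now prove Theorem 3.2. Let $F=J/\rho$ and $B=n\Lambda^{11}$.

An *item* is a pair $i=(\ell,v)$. Its *position* is $p_i=(y_v-z_{\ell,v})/\tau_\ell$, and its *level* is $1+|p_i|$. There are $O(n)$ items. Because of the trivial layer, the positions determine $(y,z)$, so we identify a point with its vector of positions. All displacements below are differences of such vectors.

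An edge $\{u,v\}$ of layer $\ell$ gives two opposite *arcs* between the items $(\ell,u)$ and $(\ell,v)$, each of weight $w_e=\pi_\ell c_{uv}\tau_\ell/\rho$. For an arc $e=(i,i')$ and a vector $x$, write $x_e=x_i-x_{i'}$. The two items share a center, so the edge contributes $w_e\phi(p_e)$ to $F$.

A point is *regular* if
$$\sum_ew_e\exp(-|p_e|)\le B\qquad\text{and}\qquad\sum_i(1+|p_i|)\le B .$$
Since $f\ge\mathrm{OPT}$, every point with $F\le\mathrm{OPT}/\rho+4n\Lambda^{10}$ is regular.

Write $\operatorname{gap}_H(p)=H(p)-\min H$. Our main technical lemma approximately finds the point at which the current gradient is halved.

**Lemma 4.1.** *Let $H$ be $F$ plus a linear function with polynomially bounded coefficients. Let $a$ be a regular point with $\operatorname{gap}_H(a)\le k$, where $n^{-O(1)}\le k\le B$. Put $g=\nabla H(a)/2$ and $H'=H-\langle g,\cdot\rangle$. With high probability, at cost $O^*(n\sqrt M)$, a run can compute $g$ and a point $a'$ with $\operatorname{gap}_{H'}(a')\le20k/\Lambda$.*

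Let $D(x)=F(a+x)-F(a)-\langle\nabla F(a),x\rangle\ge0$. Then
$$H(a+x)-H(a)=2\langle g,x\rangle+D(x),\qquad H'(a+x)-H'(a)=\langle g,x\rangle+D(x).\tag{2}$$

*Proof of Theorem 3.2.* Define a procedure $\mathrm{Min}(H,a,k)$ for inputs with $\operatorname{gap}_H(a)\le k$. If $k$ is below a small inverse polynomial $k_{\min}$, it returns $a$. Otherwise it repeats the following $O(\log n)$ times and then returns $a$: apply Lemma 4.1 with the bound $2k$, and replace $a$ by $\mathrm{Min}(H',a',k')$, where $k'=k/\sqrt\Lambda$. We call it on $F$ and the given point, with $k=n\Lambda^{10}$. The recursion has constant depth, so the lemma is used $\tilde O(1)$ times.

By (2), every point $p$ satisfies
$$\operatorname{gap}_H(p)\le\operatorname{gap}_H(a)+2\operatorname{gap}_{H'}(p).$$
We claim that within a call $\operatorname{gap}_H(a)$ stays at most $2k$, and that every point held by a nested call has $H$-gap at most $3k$. By induction, one repetition increases $\operatorname{gap}_H(a)$ by at most $4k'$, and nested points have $H$-gap at most $2k+6k'$. This proves the claim. In particular, all points passed to Lemma 4.1 are regular.

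Since $\nabla H=g+\nabla H'$, one repetition halves $\|\nabla H(a)\|$ and adds at most the gradient norm left by the recursive call. So the bound on the final gradient norm grows by a factor at most $3$ per level of the recursion. At the bottom it is $n^{O(1)}\sqrt{k_{\min}}$, because $\nabla F$ is polynomially Lipschitz. Finally, the $\psi$-terms make $F$ strongly convex, with modulus $1/B$, between any two regular points. A small enough $k_{\min}$ therefore gives the required distance. ∎

The rest of this section proves Lemma 4.1. The vector $g$ is computed by Lemma 2.2(a). Let
$$G(x)=\langle g,x\rangle+D(x),$$
and let $x^*$ be its minimizer. By (2), our task is to find $x$ with $G(x)\le G(x^*)+20k/\Lambda$, and we know that
$$2\langle g,x\rangle+D(x)\ge-k\qquad\text{for all }x.\tag{3}$$
Together with $G(x^*)\le0$, this gives $D(x^*)\le k$. This bound is the reason for halving the gradient: a small relative error in $D$ now causes only a small error in $G$.

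We use the parameters
$$\delta=\frac1\Lambda,\quad\eta=\sqrt{k/B},\quad L=14B\eta,\quad r=\frac{\eta}{\Lambda^2},\quad A=\frac{\eta}{\Lambda^4},\quad T=\lceil\Lambda^2\sqrt B\rceil .$$

### 4.1 Sampling the Edges

For an arc $e$, let $\beta_e(\alpha)=w_e(\phi'(a_e+\alpha)-\phi'(a_e))$ for $\alpha\ge0$, and $\beta_e(\alpha)=0$ for $\alpha<0$. Then
$$D(x)=\sum_e\int_0^{x_e}\beta_e+\Psi(x)+D_Z(x),$$
where $\Psi$ and $D_Z$ are the contributions of the $\psi$-terms and of $Z$. Every summand is convex, nonnegative, and zero at $0$. By regularity,
$$\sum_e\beta_e(\alpha)\le2B\alpha\qquad\text{for }0\le\alpha\le1.\tag{4}$$
Also $\Psi(x)\ge\frac12\sum_ix_i^2/(1+|a_i|+|x_i|)$, so Cauchy–Schwarz gives $\|x\|_1^2\le2\Psi(x)(B+\|x\|_1)$. Hence
$$\Psi(x)\le5k\quad\Longrightarrow\quad\|x\|_1\le L.\tag{5}$$

Take a fresh table for each layer. The *threshold* of arc $e$ is
$$\theta_e=\min\{\alpha:\beta_e(\alpha)\ge A\xi_e\}>0,$$
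or $\infty$ if there is no such $\alpha$. Thus $\Pr[\theta_e\le\alpha]=\min\{1,\beta_e(\alpha)/A\}$.

Split the term of $e$ into a *heavy part* $\int_0^{x_e}(\beta_e-A)^+$ and a *light part*
$$\int_0^{x_e}\min\{A,\beta_e\}=A\,\mathbb E(x_e-\theta_e)^+ .$$
Let $\operatorname{ramp}$ be the function that vanishes on $(-\infty,0]$ and has derivative $\min\{1,\alpha/r\}$ at $\alpha>0$. It satisfies $(\alpha-r)^+\le\operatorname{ramp}(\alpha)\le\alpha^+$.

Define $\tilde D$ from $D$ by replacing every light part with $A\operatorname{ramp}(x_e-\theta_e)$, and put $\tilde G(x)=\langle g,x\rangle+\tilde D(x)$. This function is convex and continuously differentiable. An arc contributes nothing to it while $x_e\le\theta_e$.

**Lemma 4.2.** *With high probability the following hold.*

*(a) Every $x$ with $\tilde G(x)\le k$ satisfies*
$$\tilde D(x)\le4k,\qquad\tilde G(x)\ge-k,\qquad\|x\|_1\le L,\qquad G((1-\delta)x)\le\tilde G(x)+12\delta k .$$

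*(b) $\tilde G(x^*)\le G(x^*)+2\delta k$. In particular, (a) applies to $x^*$.*

*(c) Every finite threshold satisfies $|a_e+\theta_e|=O(\log n)$.*

*Proof.* We first show that
$$D((1-\delta)x)\le(1+2\delta)\tilde D(x)+\delta k\qquad\text{whenever }\|x\|_1\le L.\tag{6}$$
Only the light parts need an argument, since the other terms do not increase when $x$ is scaled down.

Consider the scales $X=X_0,2X_0,4X_0,\dots$, where $X_0=4r/\delta$. Let $x^{(X)}$ be $x$ with every coordinate rounded toward zero to a multiple of $\delta X/8$. Then $|x^{(X)}_e-x_e|\le\delta X/4$. Put arc $e$ in *class* $X$ if $X$ is the largest scale with $x^{(X)}_e\ge X$. Only the $O(\log n)$ scales $X\le L$ occur. Arcs in no class have $x_e\le5\eta/\Lambda$, so by (4) they contribute $O(k/\Lambda^2)$ in total.

The vector $x^{(X)}$ determines all coarser roundings, and hence it determines class $X$. It has at most $8L/(\delta X)$ nonzero coordinates, so there are $\exp(\tilde O(L/(\delta X)))$ possibilities for it. For $e$ in class $X$, put $\alpha_e=x_e^{(X)}-\delta X/2$. Then
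$$(1-\delta)x_e\le\alpha_e\le x_e-r,\qquad\alpha_e\le3X .$$
Apply (1) to the variables $A(\alpha_e-\theta_e)^+\in[0,3AX]$, with a union bound over $x^{(X)}$. Summing over class $X$, we get
$$\sum_e A\,\mathbb E(\alpha_e-\theta_e)^+\le(1+2\delta)\sum_eA(\alpha_e-\theta_e)^++\tilde O(AL/\delta^2).$$
The left side is at least the sum of the light parts at $(1-\delta)x$. On the right, $(\alpha_e-\theta_e)^+\le\operatorname{ramp}(x_e-\theta_e)$ and $AL/\delta^2=14k/\Lambda^2$. Summing over the classes proves (6).

(a) If $\|x\|_1\le L$, then (6) and (3), applied at $(1-\delta)x$, give
$$\langle g,x\rangle\ge-0.6\,(k+\tilde D(x)),\qquad\text{so}\qquad\tilde G(x)\ge0.4\,\tilde D(x)-0.6\,k .$$
If moreover $\tilde G(x)\le k$, then $\tilde D(x)\le4k$. The set $\{\tilde G\le k\}$ is convex and contains $0$. By (5) and the last sentence it has no point with $\Psi=5k$, so $\Psi<5k$ throughout it. This proves the first three bounds. The last one follows from (6), $\tilde D(x)\le4k$ and $\langle g,x\rangle\ge-3k$.

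(b) The point $x^*$ does not depend on the thresholds, and $\|x^*\|_1\le L$ by (5). Apply (1) to the variables $A(x^*_e-\theta_e)^+\le AL=14k/\Lambda^4$, whose sum has mean at most $D(x^*)\le k$.

(c) The probability that $\theta_e$ is finite and $|a_e+\theta_e|>\lambda$ is at most $2w_e\exp(-\lambda)/A$. Take $\lambda$ to be a large multiple of $\log n$. ∎

We assume from now on that Lemma 4.2 holds. It suffices to find $x$ with $\tilde G(x)\le\tilde G(x^*)+6\delta k$, because then $a'=a+(1-\delta)x$ proves Lemma 4.1.

### 4.2 Proximal Steps with a Speed Limit

**Overview.** We move from $x^0=0$ toward the minimum of $\tilde G$ in about $\Lambda T$ steps. A penalty keeps each item from moving more than $r$ per step, so arcs far from their thresholds can be ignored. The penalty could delay an item that has a long way to go. We therefore record the total force it exerts on each item, and free the item once this total is large. Free items are few, and each keeps a sorted list of the thresholds ahead of it.

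**Detailed Algorithm.** Besides the current point $x^j$, we maintain the following.

- A *lazy copy* $\bar x$, initially $0$. Its entries are multiples of $r$, and $\|\bar x-x^j\|_\infty\le r$. The *slack* of arc $e$ is $\theta_e-\bar x_e$.
- A growing set $\mathcal K$ of *known* arcs, which contains every arc of slack at most $10r$.
- A growing set of *free* items, initially empty. Every other item has a *load*, initially $0$.

The maintenance of $\bar x$ and $\mathcal K$ is described under Running Time below.

Let $d=\lceil B\Lambda^7/T\rceil$. For a free item $i$, consider the unknown arcs from $i$ to non-free items. Its *out-list* consists of the $d$ such arcs of smallest slack, or all of them if there are fewer. Let $\sigma_i^+$ be the $d$-th smallest slack, or $\infty$ if there are fewer than $d$. Define the *in-list* and $\sigma_i^-$ in the same way from the arcs entering $i$.

Write $\tilde D(x;x')=\tilde G(x)-\tilde G(x')-\langle\nabla\tilde G(x'),x-x'\rangle$ and $\Delta=x-x^j$. For a step size $h\in(0,1]$, consider the problem
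$$\begin{aligned}\text{minimize}\quad&\tilde G(x)+\frac Th\tilde D(x;x^j)+\frac{4k}{r^2}\sum_{i\text{ not free}}\Big(\big(|\Delta_i|-hr/2\big)^+\Big)^2\\ \text{subject to}\quad&-\sigma_i^-/2\le\Delta_i\le\sigma_i^+/2\quad\text{for every free }i .\end{aligned}\tag{7}$$
Let $\operatorname{gain}(h)\ge0$ be $\tilde G(x^j)$ minus the optimal value. A step has three parts.

1. If $\operatorname{gain}(1)\le k/T$, take $h=1$ and call the step *full*. Otherwise find $h$ with $k/(2T)\le\operatorname{gain}(h)\le k/T$ and call the step *short*.
2. Let $x^{j+1}$ be the minimizer of (7) for this $h$.
3. For each non-free item $i$, let $\nu_i=(8k/r^2)(|\Delta_i|-hr/2)^+$ be the absolute slope of its penalty, and add $h\nu_i$ to its load. Free the item if its load is now at least $2k/(Tr)$.

The algorithm stops after $\Lambda T$ full steps.

The step size in part 1 is found by $O(\log n)$ rounds of bisection. Indeed, $\operatorname{gain}$ is nondecreasing, and it is polynomially Lipschitz for $h\ge n^{-O(1)}$. It is below $k/(2T)$ for a small inverse-polynomial $h$, because the $\psi$-terms in $\tilde D(x;x^j)$ then force $\Delta$ to be tiny.

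**Correctness.** The value $\tilde G(x^j)$ starts at $0$ and never increases. So Lemma 4.2(a) applies to every iterate, and to the minimizer of (7) for every $h$. This has three consequences:

- the total decrease of $\tilde G$ is at most $k$;
- the levels at $a+x^j$ sum to at most $15B$;
- the penalty at the minimizer of (7) is at most $k$, so $|\Delta_i|\le r$ for every non-free item.

Define the *action* of step $j$ as
$$S_j=\langle\nabla\tilde G(x^{j+1})-\nabla\tilde G(x^j),\,x^{j+1}-x^j\rangle .$$
Every convex term of $\tilde G$ makes a nonnegative contribution to it.

**Claim 4.3.** *There are at most $2\Lambda T$ steps, and $\sum_jS_j\le k/T$. At most $T$ items are freed, and no load exceeds $4k/(Tr)$.*

*Proof.* Let $\Phi$ be the sum of the first two terms of (7), and let $\Delta=x^{j+1}-x^j$. First-order optimality, tested at the feasible point $x^j$, gives
$$-\langle\nabla\tilde G(x^{j+1}),\Delta\rangle-\frac ThS_j=-\langle\nabla\Phi(x^{j+1}),\Delta\rangle\ge\sum_i\nu_i|\Delta_i| .$$
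By convexity of $\tilde G$, the step decreases $\tilde G$ by at least $TS_j$. This bounds $\sum_jS_j$.

By convexity of $\Phi$, we also have $\Phi(x^j)-\Phi(x^{j+1})\ge\sum_i\nu_i|\Delta_i|$. The penalty is at most $\sum_i\nu_i(|\Delta_i|-hr/2)$. Therefore
$$\frac r2\sum_ih\nu_i\le\operatorname{gain}(h)\le\tilde G(x^j)-\tilde G(x^{j+1}).$$
It follows that there are at most $2T$ short steps. The loads sum to at most $2k/r$, so at most $T$ items are freed. One step adds at most $2k/(Tr)$ to a load, which gives the last bound. ∎

Let $\chi$ be an antiderivative of $(1+|\alpha|)^{-1/2}$, and let $p^j=a+x^j$. Cauchy–Schwarz gives $(\chi(\alpha)-\chi(\alpha'))^2\le(\alpha-\alpha')(\psi'(\alpha)-\psi'(\alpha'))$. Hence
$$\sum_i\big(\chi(p_i^{j+1})-\chi(p_i^j)\big)^2\le S_j.\tag{8}$$
Since the levels sum to at most $15B$, we get $\|x^{j+1}-x^j\|_1\le\sqrt{30BS_j}$. With Claim 4.3 this yields
$$\sum_i\max_j|x_i^j|\le\sqrt{30B\cdot2\Lambda T\cdot k/T}=O(\sqrt\Lambda\,B\eta).\tag{9}$$

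**Claim 4.4.** *The point $x^j+\frac hT(x^*-x^j)$ is feasible in (7).*

*Proof.* Suppose a free item $i$ has $x_i^*-x_i^j>T\sigma/2$, where $\sigma=\sigma_i^+$. The case of $\sigma_i^-$ is symmetric. Then $10r<\sigma<\infty$, and the out-list has $d$ arcs $e=(i,i')$ with distinct heads. Each satisfies $\theta_e-x_e^j\le\sigma+2r$.

As $\|x^*-x^j\|_1\le2L$, at most $L/(Tr)$ of these heads have $x^*_{i'}-x^j_{i'}>T\sigma/4$. Every other arc of the list has
$$x_e^*-\theta_e\ge T\sigma/4-\sigma-2r\ge2Tr,$$
so it contributes at least $ATr$ to $\tilde D(x^*)\le4k$. Thus
$$d\le\frac L{Tr}+\frac{4k}{ATr}=\frac{14B\Lambda^2+4B\Lambda^6}{T},$$
which contradicts the choice of $d$. ∎

**Lemma 4.5.** *The final point $x$ satisfies $\tilde G(x)\le\tilde G(x^*)+6\delta k$.*

*Proof.* Let $x'$ be the point of Claim 4.4, so $x'-x^{j+1}=\frac hT(x^*-x^j)-\Delta$. Convexity and first-order optimality, tested at $x'$, give
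$$\tilde G(x^{j+1})-\tilde G(x')\le\langle\nabla\tilde G(x^{j+1})-\nabla\tilde G(x^j),x^*-x^j\rangle-\frac ThS_j+\frac1T\sum_ih\nu_i|x_i^*-x_i^j| .$$
Here we dropped the term $-\sum_i\nu_i|\Delta_i|\le0$. By the three-point identity, the inner product equals
$$\tilde D(x^*;x^j)-\tilde D(x^*;x^{j+1})-\tilde D(x^{j+1};x^j)+S_j .$$
Also $\tilde G(x')\le\tilde G(x^j)-\frac hT(\tilde G(x^j)-\tilde G(x^*))$. Combining these,
$$\frac hT\big(\tilde G(x^j)-\tilde G(x^*)\big)\le\big[\tilde G(x^j)-\tilde G(x^{j+1})\big]+\big[\tilde D(x^*;x^j)-\tilde D(x^*;x^{j+1})\big]+\frac1T\sum_ih\nu_i|x_i^*-x_i^j| .$$

Sum over all steps. The first bracket contributes at most $k$. The second contributes at most $\tilde D(x^*;0)=\tilde D(x^*)\le4k$. By the load bound and (9), the last term contributes at most
$$\frac1T\cdot\frac{4k}{Tr}\cdot O(\sqrt\Lambda\,B\eta)=O\big(kB\Lambda^{5/2}/T^2\big)\le k .$$
The weights $h/T$ sum to at least $\Lambda$, and $\tilde G(x^j)$ is nonincreasing. The lemma follows. ∎

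**Running Time.** Call an arc *explicit* in a step if it is known, joins two free items, or belongs to a list. There are at most $|\mathcal K|+T^2+2Td=|\mathcal K|+O^*(n)$ explicit arcs.

We may add to (7) the constraints $|\Delta_i|\le r$ for non-free items, since the minimizer satisfies them. Consider a non-explicit arc $e$ of finite slack $\sigma$. Then $\sigma>10r$, and $e$ has at most one free endpoint. The constraints allow $x_e$ to rise by at most $\sigma/2+r$, whereas $\theta_e-x_e^j\ge\sigma-2r$. Hence
$$x_e<\theta_e\quad\text{throughout the feasible region, for every non-explicit arc }e.\tag{10}$$

So only explicit arcs appear in (7). Each remaining term and constraint depends on a difference of two of the variables $(y,z)$, treating the fixed $y_s,y_t$ as one ground variable. Each has a closed form. Lemma 2.3 therefore solves (7) in time $O^*(n+|\mathcal K|)$.

*The lazy copy.* Let $r'=r/(c_0\log n)$ for a large constant $c_0$. Upon reaching time $j$, consider each dyadic interval $I=[j-2^\ell,j]$ with $2^\ell$ dividing $j$. We *mark* the items that moved by at least $r'$ between the two ends of $I$. For each marked item, reset $\bar x_i$ to $x_i^j$ rounded to the nearest multiple of $r$.

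The time since an item was last marked splits into $O(\log n)$ dyadic intervals, and over each of them it moved by less than $r'$. So $\|\bar x-x^j\|_\infty\le r$, as required.

*The known arcs.* After a step, we check the explicit arcs directly. A non-explicit arc whose slack has dropped to at most $10r$ has a marked endpoint. By (10) it satisfies $0<\theta_e-x_e^j\le12r$. By Lemma 4.2(c), the levels of its endpoints then differ by $O(\log n)$.

For each interval $I$ ending now, each layer, and each power of two $R$, define two sets of items of that layer:

- $V_1$ contains the items marked because of $I$ whose current level is in $[R,2R)$;
- $V_2\supseteq V_1$ contains the items of level at least $R-O(\log n)$.

It suffices to search $V_1\times V_2$ and $V_2\times V_1$. At time $0$ we search all pairs once.

To search, put $\alpha=\bar x_e+10r$. Slack at most $10r$ means $A\xi_e\le\beta_e(\alpha)$. In that case $\alpha\ge r$, and by Lemma 4.2(c) the distance $\lambda$ from $0$ to the interval $[a_e,a_e+\alpha]$ is $O(\log n)$. For every $\alpha>0$,
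$$\beta_e(\alpha)=w_e\int_{a_e}^{a_e+\alpha}\exp(-|\mu|)\,d\mu=\Theta\big(w_e\min\{1,\alpha\}\exp(-\lambda)\big).$$
For all integers $0\le i_1,i_2\le O(\log n)$, take the simple set of arcs of the layer with
$$\alpha\ge2^{-i_1},\qquad a_e\le i_2,\qquad a_e+\alpha\ge-i_2 .$$
Choose a power of two $q$ such that $qc_e=\Theta(w_e2^{-i_1}\exp(-i_2)/A)$, with a large enough constant. This is possible because $w_e/c_e$ is constant on a layer. Use Lemma 2.2(b) to list the unknown arcs of this set with $\xi_e\le qc_e$, and add them to $\mathcal K$.

This finds every arc that must become known. Conversely, there is a constant $c_1$ such that every arc added to $\mathcal K$ satisfies, at that moment,
$$A\xi_e\le c_1\,\beta_e(\bar x_e+10r).\tag{11}$$

**Claim 4.6.** *Over all searches, $\sum\sqrt{|V_1||V_2|}=O^*(n)$. The total number of markings is also $O^*(n)$.*

*Proof.* Let $S_I$ be the total action of the steps in $I$. For an item of $V_1$, the value $\chi(p_i)$ changed over $I$ by at least $r'/\sqrt{3R}$. By (8) and Cauchy–Schwarz, the squares of these changes sum to at most $|I|S_I$. So $|V_1|\le3R|I|S_I/r'^2$.

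The levels sum to at most $15B$, so $|V_2|=\tilde O(B/R)$. The factor $R$ cancels in the product:
$$\sqrt{|V_1||V_2|}=\tilde O\big(\sqrt{B|I|S_I}/r\big).$$
Over the intervals of one length, Claim 4.3 and Cauchy–Schwarz give $\sum_I\sqrt{|I|S_I}\le\sqrt{2\Lambda k}$. The total is thus $\tilde O(\sqrt{\Lambda kB}/r)=O^*(n)$. The second statement follows from $|V_1|\le\sqrt{|V_1||V_2|}$. ∎

**Claim 4.7.** *With high probability, $|\mathcal K|=O^*(n)$ at the end.*

*Proof.* Let $m_e\ge0$ be the largest value ever taken by $\bar x_e$, and define
$$\mathcal K_1=\{e:A\xi_e\le c_1\beta_e(m_e+10r)\},\qquad\mathcal K_2=\{e:\theta_e\le m_e-3r\}.$$
By (11), $\mathcal K\subseteq\mathcal K_1$.

We first bound $\mathcal K_2$. For $e\in\mathcal K_2$, the value $x_e^j$ starts at $0$ and at some time is at least $\theta_e+r$. Let $\lambda_j$ be the length of the part of $[\theta_e,\theta_e+r]$ that it traverses in step $j$. Then $\sum_j\lambda_j\ge r$, and the ramp of $e$ contributes at least $A\lambda_j^2/r$ to $S_j$. Its total contribution is thus at least $Ar/(2\Lambda T)$. Claim 4.3 gives
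$$|\mathcal K_2|\le2\Lambda k/(Ar)=O^*(n).$$

Next we compare the two sets. The derivative of $\beta_e$ changes by a constant factor over any positive interval of length $O(r)$. Hence
$$\beta_e(m_e+10r)=O\big(\beta_e(m_e-3r)+\beta_e(14r)\big).$$
Fix a possible history of $\bar x$, which fixes all the $m_e$. Both $|\mathcal K_1|$ and $|\mathcal K_2|$ are then sums of independent indicators, and by (4),
$$\mathbb E|\mathcal K_1|=O\big(\mathbb E|\mathcal K_2|+Br/A\big).$$
By Claim 4.6, the actual history consists of $O^*(n)$ markings, each described by $O(\log n)$ bits. Apply (1) with a union bound over all $\exp(O^*(n))$ such histories. We obtain $|\mathcal K_1|\le O(|\mathcal K_2|)+O^*(n)=O^*(n)$. ∎

*The lists.* A free item $i$ stores its unknown arcs $e=(i,i')$ to non-free items in a search tree keyed by $\theta_e+\bar x_{i'}$, and stores its entering arcs likewise. This is the order by slack, and it does not depend on $\bar x_i$. Building the trees of one item takes time $\tilde O(n)$. Marking or freeing an item changes $O(T)$ entries in the other trees, and making an arc known changes $O(1)$.

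We can now add up the costs. There are $O^*(\sqrt n)$ steps, and each spends $O^*(n)$ time on reading the lists, solving (7) and marking items. The trees take $O^*(nT)$ time in total. By Lemma 2.2(b) and Claims 4.6 and 4.7, all searches together cost $O^*(n^{3/2}+n\sqrt M)$. Since $M\ge n$, the total is $O^*(n\sqrt M)$. This proves Lemma 4.1 and completes the proof of Theorems 1.1 and 1.2. ∎

## 5 Open Problems

- Can All-Pairs Max-Flow be solved in time $n^{\omega(1,1,2)+o(1)}$? In our algorithm a single gradient evaluation already costs $n\sqrt M$, so this needs a new idea. The question is open even for deterministic verification [Tra26].
- Can the bound $n^2m$ be beaten at every density $m=n^{1+\Omega(1)}$ for general capacities? Our algorithm spends $n^{3/2}$ time per pair however fast matrices are multiplied, while the lower bounds of [KT18, AKT20] match $n^2m$ only for near-linear $m$.
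- Is there a deterministic subquartic algorithm? Our clusters and thresholds both rely on sampling.

## References

- **[AGI+19]** A. Abboud, L. Georgiadis, G. F. Italiano, R. Krauthgamer, N. Parotsidis, O. Trabelsi, P. Uznański, D. Wolleb-Graf. Faster algorithms for all-pairs bounded min-cuts. ICALP 2019.
- **[AJ23]** S. Akmal, C. Jin. An efficient algorithm for all-pairs bounded edge connectivity. arXiv:2305.02132.
- **[AKT20]** A. Abboud, R. Krauthgamer, O. Trabelsi. New algorithms and lower bounds for all-pairs max-flow in undirected graphs. SODA 2020. arXiv:1901.01412.
- **[ALPS23]** A. Abboud, J. Li, D. Panigrahi, T. Saranurak. All-pairs max-flow is no harder than single-pair max-flow: Gomory–Hu trees in almost-linear time. FOCS 2023.
- **[Ass24]** S. Assadi. A simple $(1-\varepsilon)$-approximation semi-streaming algorithm for maximum (weighted) matching. SOSA 2024.
- **[CKL+22]** L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
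- **[Cla95]** K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. J. ACM, 1995.
- **[CLL13]** H. Y. Cheung, L. C. Lau, K. M. Leung. Graph connectivities, network coding, and expander graphs. SIAM J. Comput., 2013.
- **[CT93]** G. Chen, M. Teboulle. Convergence analysis of a proximal-like minimization algorithm using Bregman functions. SIAM J. Optim., 1993.
- **[DGH26]** Deterministic Gomory–Hu trees in polylog maxflows. arXiv:2612.34901.
- **[GH61]** R. E. Gomory, T. C. Hu. Multi-terminal network flows. J. SIAM, 1961.
- **[HLSW23]** Z. Huang, Y. Long, T. Saranurak, B. Wang. Tight conditional lower bounds for vertex connectivity problems. STOC 2023.
- **[HS90]** D. S. Hochbaum, J. G. Shanthikumar. Convex separable optimization is not much harder than linear optimization. J. ACM, 1990.
- **[KT18]** R. Krauthgamer, O. Trabelsi. Conditional lower bounds for all-pairs max-flow. ACM Trans. Algorithms, 2018.
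- **[LS14]** Y. T. Lee, A. Sidford. Path finding methods for linear programming. FOCS 2014.
- **[LU18]** F. Le Gall, F. Urrutia. Improved rectangular matrix multiplication using powers of the Coppersmith–Winograd tensor. SODA 2018.
- **[LV21]** Y. T. Lee, S. Vempala. Tutorial on the robust interior point method. arXiv preprint, 2021.
- **[Mat91]** J. Matoušek. Computing dominances in $E^n$. Inf. Process. Lett., 1991.
- **[SW19]** T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
- **[Tra25]** O. Trabelsi. (Almost) ruling out SETH lower bounds for all-pairs max-flow. SODA 2025. arXiv:2304.04667.
- **[Tra26]** O. Trabelsi. Rounded potentials certify exact maximum flow. arXiv:2611.20475.
- **[Uzn26]** P. Uznański. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494.
- **[Wic26]** A. Wice. Maximum flow and minimum-cost flow in near-linear time. arXiv:2612.21496.
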